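\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{algo}[thm]{Algorithm}
\newtheorem{remark}[thm]{Remark}

\newcommand\NN{\mathbb{N}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\CC{\mathbb{C}}
\newcommand\mm{\mathbf{m}}
\newcommand\pp{\mathbf{p}}
\newcommand\ww{\mathbf{w}}
\newcommand\g{\mathfrak{g}}
\newcommand\gl{\mathfrak{gl}}
\newcommand\area{\operatorname{area}}
\newcommand\inv{\operatorname{inv}}
\newcommand\tr{\operatorname{tr}}
\newcommand\End{\operatorname{End}}
\newcommand\inc{\operatorname{in}}
\newcommand\qbinom[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title[Refined $e$-positivity in all Lie types]
{Refined $e$-positivity in all Lie types via marked traces and wall-crossing}
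\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Huh, Hwang, Kim, Kim and Oh expressed the $e$-coefficients of
  Abreu--Nigro's functions $g_{\mm,k}(x;q)$ through Hikita's probabilities,
  and deduced that they are nonnegative at $q=1$. We show that these
  coefficients belong to a family $c^\eta_\mu(u)$ attached to a Lie algebra,
  a minuscule weight $\eta$, and an arbitrary monomial $u$ in the Chevalley
  generators. We prove that $c^\eta_\mu(u)$ is a Laurent polynomial with
  nonnegative integer coefficients in every simply laced type, and a
  nonnegative integer in every finite type when $q=1$. The $g$-functions
  arise from $\gl_n$, its vector representation, and one monomial for each
  Hessenberg function.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Hessenberg function} is a weakly increasing map $\mm:[n]\to[n]$ with
$\mm(i)\ge i$. It determines a unit interval graph whose edges are the pairs
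$i<j\le\mm(i)$. We write $\area(\mm)$ for the number of edges. Extending a
construction of Stanley \cite{Stanley}, Shareshian and Wachs \cite{SW}
attached to this graph the symmetric function
\[
  X_\mm(x;q)=\sum_{\kappa}q^{\inv_\mm(\kappa)}x_{\kappa(1)}\cdots x_{\kappa(n)}.
\]
Here $\kappa$ runs over the proper colorings, and $\inv_\mm(\kappa)$ counts
the edges $i<j$ with $\kappa(i)>\kappa(j)$.

Hikita \cite{Hikita} settled the Stanley--Stembridge conjecture by writing
the coefficient of $e_\lambda$ in $X_\mm(x;q)$ as a sum, over standard Young
tableaux of shape $\lambda$, of rational functions that are nonnegative for
$q>0$. Let $c_{\lambda,k}(\mm;q)$ be the part of this sum coming from
tableaux with $n$ in column $k$. Earlier, by projecting Hessenberg varieties
to projective space, Abreu and Nigro \cite{AN} had found a decomposition
\begin{equation}\label{eq:AN}
  X_\mm(x;q)=\sum_{k=1}^n[k]_q\,e_k(x)\,g_{\mm,n-k}(x;q),
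  \qquad [k]_q=1+q+\dots+q^{k-1}.
\end{equation}
The $e$-coefficients of the functions $g_{\mm,j}$ are polynomials in $q$,
and they conjectured that these lie in $\NN[q]$. Huh, Hwang, Kim, Kim and Oh
proved that the two refinements agree.

\begin{thm}[{\cite[Theorem~1.8 and Corollary~1.9]{HHKKO}}]\label{thm:HHKKO}
  For $1\le k\le n$,
  \[
    e_k(x)\,g_{\mm,n-k}(x;q)
    =\sum_{\lambda\vdash n}\frac{c_{\lambda,k}(\mm;q)}{[k]_q}\,e_\lambda(x).
  \]
  In particular, $g_{\mm,n-k}(x;1)$ is $e$-positive.
\end{thm}

They also gave a Schur expansion for the sum of these functions over $k$.

The $e$-positivity of $X_\mm(x;q)$ over $\NN[q]$ has since been proved by
OpenAI \cite{OpenAI}. In their work on Hessenberg varieties of type $C$,
Jeong and Lee \cite[Theorem~3.3]{JL} strengthened it to a two-alphabet
statement for unit interval graphs with a marked end segment. At $q=1$,
Vailaya \cite{Vailaya} extended Hikita's theorem to proper circular arc
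graphs. Our aim is to show that the refined positivity requires neither a
graph nor the general linear group.

\subsection{Main Results}

Let $\g$ be a complex semisimple Lie algebra or $\gl_n$, with weight lattice
$P$, Weyl group $W$, simple roots $\alpha_i$ $(i\in I)$, and invariant form
$(\ ,\ )$. We treat two settings together.
\begin{itemize}
\item[(Q)] $\g$ is simply laced, $v$ is an indeterminate, and $U=U_v(\g)$.
\item[(C)] $\g$ is of any type, $v=1$, and $U=U(\g)$. Here $\NN[v^{\pm1}]$
  means $\NN$.
\end{itemize}
All modules are finite-dimensional weight modules $M=\bigoplus_\mu M_\mu$.
Let $1_\mu$ be the projection onto $M_\mu$, and let $K_\eta$ act on $M_\mu$
by $v^{(\eta,\mu)}$. A \emph{monomial} is a product of divided powers
\begin{equation}\label{eq:monomial}
  u=Z_r^{(a_r)}\cdots Z_1^{(a_1)}1_\nu,\qquad Z_j\in\{E_i,F_i:i\in I\},
\end{equation}
of total weight zero. Its length and the order of its factors are arbitrary.

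Fix a \emph{minuscule} weight $\eta$. By this we mean that $\eta$ is dominant
and is the only dominant weight in $\eta-\sum_i\NN\alpha_i$, so $\eta=0$ is
allowed. Put
\[
  P_\eta^+=\{\mu\in P:(\mu,\alpha_i)\ge0\text{ whenever }(\eta,\alpha_i)=0\}.
\]
Let $\xi$ be a highest weight vector of the simple module $V(\eta)$, and let
$\xi^*$ be the linear form extracting the coefficient of $\xi$. Given modules
$V,V'$ and $\varphi\in\End_U(V\otimes V(\eta))$, define
\[
  \varphi_\eta(x)=(1\otimes\xi^*)\varphi(x\otimes\xi)\quad(x\in V),
  \qquad D=K_\eta^{-1}\varphi_\eta\otimes K_\eta .
\]
We call $D$ an \emph{$\eta$-marker} on $M=V\otimes V'$. It takes over the role
of the vertex $1$ in Theorem~\ref{thm:HHKKO}.

\begin{thm}\label{thm:main}
  For every monomial $u$ there are unique scalars $c^\eta_\mu(u)$,
  $\mu\in P_\eta^+$, such that
  \begin{equation}\label{eq:main}
    \tr(uD\mid M)=\sum_{\mu\in P_\eta^+}c^\eta_\mu(u)\,\tr(D\mid M_\mu)
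  \end{equation}
  for all $\eta$-markers $(M,D)$. Moreover,
  $c^\eta_\mu(u)\in\NN[v^{\pm1}]$.
\end{thm}

For $\eta=0$, the number $c^0_\lambda(u)$ is the trace of $u$ on the virtual
module whose character is the orbit sum of $\lambda$. Its positivity is the
analog of the Shareshian--Wachs $e$-positivity. Taking $\varphi=1$, with $V$
or $V'$ trivial, gives the markers $K_\eta^{\pm1}$. Hence the other
coefficients refine it, as in \eqref{eq:AN}.

\begin{cor}
  For $u$ as in \eqref{eq:monomial}, every dominant $\lambda$, and either
  sign,
  \[
    c^0_\lambda(u)=\sum_{\mu\in W\lambda\cap P_\eta^+}
    v^{\pm(\eta,\mu-\nu)}c^\eta_\mu(u)\in\NN[v^{\pm1}].
  \]
\end{cor}

In Section~\ref{sec:hess} we attach a monomial $u_\mm$ of $U_v(\gl_n)$ to each
Hessenberg function.

\begin{cor}\label{cor:g}
  Let $q=v^{-2}$ and $\eta=(1,0,\dots,0)$. For $1\le k\le n$,
  \[
    g_{\mm,n-k}(x;q)=v^{k-1-\area(\mm)}
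    \sum_{\lambda\vdash n-k}c^\eta_{(k,\lambda)}(u_\mm)\,e_\lambda(x).
  \]
  Thus $g_{\mm,n-k}(x;q)$ is $e$-positive over $\NN[q]$, and
  $c_{\lambda,k}(\mm;q)/[k]_q\in\NN[q]$.
\end{cor}

For the particular monomials $u_\mm$ and $\eta=(1^d,0^{n-d})$, the positivity
in Theorem~\ref{thm:main} amounts to the theorem of Jeong and Lee; see
Remark~\ref{rem:JL}. So the last sentence of Corollary~\ref{cor:g} can also be
deduced from their work and Lemma~\ref{lem:Y}. Theorem~\ref{thm:main} goes
further by allowing all monomials and all Lie types. Here is a consequence that
uses both freedoms. Let $G$ be $GL_n$ or the simply connected group of $\g$,
with maximal torus $H$.

\begin{cor}\label{cor:TP}
  For $\mu\in P_\eta^+$ there is a unique regular, conjugation-equivariant map
  $\Phi_\mu:G\to\End V(\eta)$ with
  $\Phi_\mu(h)\xi=\sum_{\nu\in W_\eta\mu}h^\nu\xi$ for $h\in H$, where $W_\eta$
  is the stabilizer of $\eta$. For any Chevalley generators $Z_1,\dots,Z_r$,
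  \[
    \xi^*\,\Phi_\mu\bigl(\exp(t_rZ_r)\cdots\exp(t_1Z_1)\,h\bigr)\,\xi
  \]
  is a nonnegative integer combination of the functions
  $t_1^{a_1}\cdots t_r^{a_r}h^\nu$.
\end{cor}

The minuscule hypothesis cannot be dropped (Remark~\ref{rem:sharp}). We do not
know whether positivity holds for generic $v$ when $\g$ is not simply laced.
We have no analog of Hikita's tableau formula for general monomials, and our
proof does not apply to arbitrary Kazhdan--Lusztig basis elements.

The method has several sources. Proving $e$-positivity in a quantum torus by
examining incoming coefficients is the approach of \cite{OpenAI,JL}, and a
rotation and stabilization step for unit interval graphs appears in \cite{JL}.
For $SL_2$, Mandel and Qin \cite{MQ} used Dehn twists to identify orbit sums
with theta functions. Our seeds are circular versions of those of Fock and
Goncharov \cite{FG}, and the underlying positivity is that of scattering
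diagrams \cite{GHKK,DM}. Our main observation is that the rotation can be
carried out in any type using only the commutation of $E_i$ with $F_j$, once
the marker is split into two operators.

\subsection{Organization}
Section~\ref{sec:prelim} collects the results that we quote, and
Section~\ref{sec:inc} derives three properties of incoming coefficients.
Section~\ref{sec:words} encodes marked traces by circular words.
Section~\ref{sec:rot} presents the rotation algorithm and proves
Theorem~\ref{thm:main}. Corollaries~\ref{cor:g} and \ref{cor:TP} are proved in
Sections~\ref{sec:hess} and \ref{sec:TP}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quantum groups}
Scalars lie in a field containing $\CC$ and the required roots of $v$. Short
roots have squared length $2$. We put $d_i=(\alpha_i,\alpha_i)/2$ and
$\alpha_i^\vee=\alpha_i/d_i$. The coproduct is
\[
  \Delta E_i=E_i\otimes1+K_{\alpha_i}\otimes E_i,\qquad
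  \Delta F_i=F_i\otimes K_{\alpha_i}^{-1}+1\otimes F_i.
\]
For $b\ge0$ let $B_b(z)=\prod_{j=1}^b(1+v^{b+1-2j}z)$ and
$B_{-b}(z)=B_b(z)^{-1}$. Then $B_b(z)=\sum_{t\ge0}\qbinom bt z^t$ for all
$b\in\ZZ$, and
\begin{equation}\label{eq:pal}
  B_b(z^{-1})=z^{-b}B_b(z)\qquad(b\ge0).
\end{equation}
We have $E_iF_j=F_jE_i$ for $i\ne j$ and, by \cite[23.1.3]{Lusztig},
\begin{equation}\label{eq:EF}
  F_i^{(a')}E_i^{(a)}1_\mu=\sum_{t\ge0}
  \qbinom{a'-a-(\alpha_i^\vee,\mu)}{t}E_i^{(a-t)}F_i^{(a'-t)}1_\mu .
\end{equation}
Divided powers with negative exponent are zero.

\subsection{The $g$-functions}
Let $\pp_n$ be the Hessenberg function of the path on $n$ vertices, and let
$\mm_1+\mm_2$ correspond to the disjoint union of graphs. The \emph{restricted
modular law} \cite[Definition~3.1]{HHKKO} is a system of linear relations on
functions of $\mm$. We need only the following facts from \cite{HHKKO}.
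\begin{itemize}
\item[(H1)] A function satisfying this law is determined by its values on sums
  of paths (Theorem~3.7).
\item[(H2)] The law holds for $g_{\mm,j}$ (Proposition~4.4) and for every
  coefficient of
  \[
    Y_\mm=\sum_{\kappa\text{ proper},\ \kappa(1)=1}
    q^{\inv_\mm(\kappa)}x_{\kappa(1)}\cdots x_{\kappa(n)}
  \]
  (Proposition~4.16, where colorings are written as $P$-arrays).
\item[(H3)] If $\mm=\mm_1+\mm_2$ and $\mm_1$ has length $n_1$, then
  $g_{\mm,n-k}=g_{\mm_1,n_1-k}X_{\mm_2}$, read as zero for $k>n_1$
  (Proposition~5.2).
\item[(H4)] For $j<n$, the function $g_{\pp_n,j}$ is the coefficient of $t^j$
  in $R(t)=\bigl(1-\sum_{a\ge1}([a]_q-1)e_at^a\bigr)^{-1}$ (Section~6.1).
\end{itemize}

\subsection{Scattering diagrams}
A \emph{seed} consists of a lattice $\Gamma$ with a rational skew form
$\langle\ ,\ \rangle$, a finite linearly independent set $A\subset\Gamma$, and
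positive integers $d_\gamma$ $(\gamma\in A)$ such that
\[
  b_\gamma(m):=\langle m,\gamma\rangle/d_\gamma\in\ZZ\qquad(m\in\Gamma).
\]
In setting (Q) we require all $d_\gamma=1$. The \emph{mutation} of $A$ at
$\gamma\in A$ replaces $\gamma$ by $-\gamma$ and each other $\gamma'\in A$ by
$\gamma'+\max(b_\gamma(\gamma'),0)\gamma$. It keeps the integers $d$.

Write $p\preceq m$ if $p\in m+\NN A$. A \emph{series} is a formal sum
$f=\sum_m f[m]X^m$ whose support is contained in finitely many sets $m+\NN A$.
Let $z_\gamma$ be the shift $X^m\mapsto X^{m+\gamma}$.

A \emph{wall} with \emph{exponent} $\gamma\in\NN A\setminus\{0\}$ is a
polyhedral cone spanning the hyperplane $y(\gamma)=0$ of
$\operatorname{Hom}(\ZZ A,\mathbb R)$, together with power series $\Psi_s(z)$
for $s\in\langle\Gamma,\gamma\rangle$. These have constant term $1$ and satisfy
$\Psi_0=1$ and $\Psi_{-s}=\Psi_s^{-1}$. Crossing the wall from $y(\gamma)<0$ to
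$y(\gamma)>0$ acts on series by
\[
  X^m\longmapsto\Psi_{\langle m,\gamma\rangle}(z_\gamma)X^m,
\]
and the opposite crossing acts by the inverse. The operator of a generic path
is the composite of its crossings.

\begin{thm}[\cite{GHKK,DM}]\label{thm:scat}
  To each seed one can attach a set of walls, with finitely many of any given
  exponent, such that the following hold.
  \begin{enumerate}
  \item The operator of a generic path depends only on its endpoints.
  \item For $s>0$, every $\Psi_s$ has coefficients in $\NN[v^{\pm1}]$.
  \item For $\gamma\in A$, the only wall in $y(\gamma)=0$ is the whole
    hyperplane, with exponent $\gamma$ and $\Psi_s=B_{s/d_\gamma}$.
  \item Let $A'$ be the mutation at $\gamma\in A$, and let
    $T(m)=m+b_\gamma(m)\gamma$. A path in the half-space $y(\gamma)>0$ has the
    same operator for $A$ and $A'$. If a path in $y(\gamma)<0$ has operator $O$
    for $A$, then its image under $y\mapsto y\circ T^{-1}$ has operator
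    $TOT^{-1}$ for $A'$.
  \end{enumerate}
\end{thm}

These are the consistency, positivity and mutation invariance of cluster
scattering diagrams. See \cite[Theorems~1.12, 1.13 and 1.24]{GHKK} for (C),
where the ambient space is the negative of ours, and
\cite[Sections~2 and 4]{DM} for (Q). The walls depend only on the exchange
data, and their action on $X^m$ depends only on the integers $b_\gamma(m)$.
Hence the case of principal coefficients covers every lattice $\Gamma$.

\section{Incoming coefficients}\label{sec:inc}

This section recasts standard properties of theta functions
\cite{GHKK,DM} in the form that we need. The cone
$\mathcal C=\{y:y(\gamma)>0\text{ for all }\gamma\in A\}$ meets no wall. For a
series $f$ and a generic point $y$, let $f_y$ be the image of $f$ under a path
from $\mathcal C$ to $y$. For $p\in\Gamma$ put
$y_p=\langle\,\cdot\,,p\rangle$, and define the \emph{incoming coefficient}
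\[
  \inc_p(f)=f_y[p]\qquad\text{for generic $y$ sufficiently close to $y_p$}.
\]
This is well defined. Only finitely many walls can affect the coefficient of
$X^p$. A wall through $y_p$ has $\langle p,\gamma\rangle=0$, so it does not
affect that coefficient.

\begin{lem}\label{lem:theta}
  A series is determined by its incoming coefficients, and $\inc_p(f)\ne0$
  implies that $p\preceq m$ for some $m$ in the support of $f$. For each $p$
  there is a series $\vartheta_p$ with $\inc_m(\vartheta_p)=\delta_{m,p}$ for
  all $m$. Its coefficients lie in $\NN[v^{\pm1}]$.
\end{lem}

\begin{proof}
  The difference $\inc_p(f)-f[p]$ is a linear combination of the $f[m]$ with
  $m\succ p$. This triangularity gives the first sentence, and the existence of
  $\vartheta=\vartheta_p$ with support in $p+\NN A$.

  We prove $\vartheta_y[m]\in\NN[v^{\pm1}]$ for all generic $y$, by induction on
  the sum of the coordinates of $m-p\in\NN A$. Consider the ray $y+sy_m$,
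  $s\ge0$. Since walls are cones, the coefficient of $X^m$ is $\delta_{m,p}$ for
  large $s$. Now let $s$ decrease to $0$. A wall with exponent $\gamma$ is
  crossed towards its positive side exactly when $\langle m,\gamma\rangle>0$.
  So each crossing acts on the terms with exponents in $m+\ZZ\gamma$ by
  $\Psi_{|\langle m,\gamma\rangle|}(z_\gamma)$. It therefore adds to the
  coefficient of $X^m$ an $\NN[v^{\pm1}]$-combination of the coefficients of
  $X^{m-t\gamma}$, $t>0$. These lie in $\NN[v^{\pm1}]$ by induction.
\end{proof}

\begin{lem}\label{lem:ray}
  If $\langle m,p\rangle\le0$ for every $m\succeq p$ in the support of $f$, then
  $\inc_p(f)=f[p]$.
\end{lem}

\begin{proof}
  A ray leaving $\mathcal C$ in the direction $y_p$ crosses only walls with
  $\langle\gamma,p\rangle<0$. If a term $X^m$ of $f$ contributes to $X^p$, then
  $p=m+\sum_j\gamma_j$ for some such exponents $\gamma_j$. Hence
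  $0=\langle m,p\rangle+\sum_j\langle\gamma_j,p\rangle$, and the sum must be
  empty.
\end{proof}

\begin{lem}\label{lem:mut}
  Let $A'$ be the mutation at $\gamma$, and put $b=b_\gamma$. Suppose that $f$
  and $f'$ have finite support and
  \begin{equation}\label{eq:mut}
    f[m]=\sum_{t\ge0}\qbinom{b(m)}{t}f'[m+t\gamma]\qquad(m\in\Gamma).
  \end{equation}
  Then $\inc_p(f)$, computed for $A$, equals $\inc_{p'}(f')$, computed for $A'$,
  where $p'=p+\max(b(p),0)\gamma$.
\end{lem}

\begin{proof}
  The cones $\mathcal C$ and $\mathcal C'$ of the two seeds lie on opposite
  sides of $y(\gamma)=0$ and share a facet. Consider the terms with a fixed
  value $b=b(m)$, and put $z=z_\gamma$. Then \eqref{eq:mut} reads
  $f=B_b(z^{-1})f'$.

  Thus, for the seed $A'$, crossing the facet out of $\mathcal C'$ turns $f'$
  into $f$. If $b(p)\le0$, then $y_p(\gamma)\ge0$, and we can approach $y_p$
  inside $y(\gamma)>0$. The claim follows from Theorem~\ref{thm:scat}(4).

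  For the seed $A$, crossing the facet out of $\mathcal C$ turns $f$ into
  $B_{-b}(z)f$. This equals $z^{-b}f'=T^{-1}f'$. To see this, apply
  \eqref{eq:pal} to $f=B_b(z^{-1})f'$ when $b\ge0$, and to $f'=B_{-b}(z^{-1})f$
  when $b<0$. If $b(p)>0$, we approach $y_p$ inside $y(\gamma)<0$. Since $T$
  preserves the skew form, $y\mapsto y\circ T^{-1}$ sends $y_p$ to $y_{Tp}$. It
  also fixes the facet. So Theorem~\ref{thm:scat}(4) applies again.
\end{proof}

\section{Circular words and marked traces}\label{sec:words}

\subsection{The seed of a circular word}
A \emph{circular word} $\ww$ is a cyclic sequence of letters. Each letter $k$
has a sign $\epsilon_k=\pm1$ and a label in $I\sqcup\{*\}$. We require that
every $i\in I$ occurs with both signs, and that $*$ occurs exactly once with
each sign. The two letters labeled $*$ are \emph{special}, and the others are
\emph{ordinary}. Put $\beta_k=\alpha_i$ if $k$ has label $i$, and
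$\beta_k=-\eta$ if $k$ is special. Let $k^-$ and $k^+$ be the gaps just before
and just after $k$.

A \emph{loop} $m$ assigns a weight $m(o)\in P$ to each gap $o$ and a
\emph{power} $a_k(m)\in\ZZ$ to each letter, subject to
\[
  m(k^+)-m(k^-)=\epsilon_ka_k(m)\beta_k .
\]
Let $\Gamma_\ww$ be the lattice of loops. With
$\bar m_k=\frac12(m(k^-)+m(k^+))$, define
\begin{equation}\label{eq:form}
  \langle m,p\rangle=\frac12\sum_k
  \Bigl(a_k(p)(\beta_k,\bar m_k)-a_k(m)(\beta_k,\bar p_k)\Bigr).
\end{equation}
The $k$-th summand does not change if $\bar m_k$ and $\bar p_k$ are replaced by
the values of $m$ and $p$ at $k^-$, or by their values at $k^+$.

Let $k$ have label $i\in I$, and let $l$ be the next letter with that label.
The \emph{face} $\gamma_{kl}$ is the loop with weight $-\alpha_i$ on the gaps
from $k^+$ to $l^-$ and weight $0$ elsewhere. Its only nonzero powers are
$a_k=-\epsilon_k$ and $a_l=\epsilon_l$. The set $A_\ww$ of faces is linearly
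independent, and
\begin{equation}\label{eq:face}
  \langle m,\gamma_{kl}\rangle=\frac12\Bigl(\alpha_i,\
  \epsilon_lm(l^+)-\epsilon_km(k^-)+\sum_ja_j(m)\beta_j\Bigr),
\end{equation}
where $j$ runs over the letters strictly between $k$ and $l$. Modulo $2P$, the
second argument is congruent to
$m(l^+)-m(k^-)-\sum_j\epsilon_ja_j(m)\beta_j\in\ZZ\alpha_i$. So \eqref{eq:face}
lies in $d_i\ZZ$, and $d_{\gamma_{kl}}=d_i$ defines a seed. Note that
\begin{equation}\label{eq:order}
  p\preceq m\quad\Longrightarrow\quad
  m(o)-p(o)\in\textstyle\sum_i\NN\alpha_i\ \text{ for every gap }o.
\end{equation}

Suppose that a positive letter $k$ is immediately followed by a negative letter
$l$. The \emph{swap} of $k$ and $l$ interchanges them, producing a word $\ww'$.
It is \emph{essential} if $k$ and $l$ have the same label $i\in I$. Let
$\sigma:\Gamma_\ww\to\Gamma_{\ww'}$ be the isomorphism that preserves the power
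of every letter and the weight of every gap except the middle one. The new
middle weight is $m(k^-)+m(l^+)-m(k^+)$.

\begin{lem}\label{lem:swap}
  The map $\sigma$ preserves the skew form. For an inessential swap,
  $\sigma A_\ww=A_{\ww'}$. For an essential swap, $\sigma^{-1}A_{\ww'}$ is the
  mutation of $A_\ww$ at $\gamma=\gamma_{kl}$, and
  \begin{equation}\label{eq:b}
    b_\gamma(m)=-\tfrac12\bigl(\alpha_i^\vee,\,m(k^-)+m(l^+)\bigr)
    =a_l(m)-a_k(m)-(\alpha_i^\vee,m(k^-)).
  \end{equation}
\end{lem}

\begin{proof}
  Put $\delta m=m(l^+)-m(k^-)=a_k(m)\beta_k-a_l(m)\beta_l$. Evaluate the
  summands of $k$ and $l$ in \eqref{eq:form} at the outer gaps. The swap changes
  their sum by $\frac12\bigl((\delta p,\delta m)-(\delta m,\delta p)\bigr)=0$.

  In an inessential swap, each face has power zero at $k$ or at $l$, and
  $\sigma$ sends it to the corresponding face.

  In an essential swap, \eqref{eq:b} is a case of \eqref{eq:face}. The loop
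  $\sigma\gamma$ has middle weight $\alpha_i$, so it is the negative of the new
  middle face. A face of another label is constant on the three gaps involved.
  It is sent to a face, and its value of $b_\gamma$ is at most $0$. A face
  $\gamma'\ne\gamma$ of label $i$ vanishes on the middle gap and equals
  $-\alpha_i$ on exactly $b_\gamma(\gamma')\in\{0,1,2\}$ of the two outer gaps.
  Hence $\sigma(\gamma'+b_\gamma(\gamma')\gamma)$ is the corresponding new face.
\end{proof}

To each swap we attach a bijection $\rho:\Gamma_\ww\to\Gamma_{\ww'}$. It is
$\sigma$ if the swap is inessential, and
\[
  \rho(p)=\sigma\bigl(p+\max(b_\gamma(p),0)\gamma\bigr)
\]
otherwise. In the second case $\rho$ lowers the powers of $k$ and $l$ by
$\max(b_\gamma(p),0)$ and fixes all other powers.

\subsection{Splitting the marker}
Fix a marker $D$ given by $V,V',\varphi$. For $N\ge0$ put
$M^N=V\otimes V(\eta)^{\otimes N}\otimes V'$, so that $M^0=M$. Define
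$\iota:M^N\to M^{N+1}$ and $\pi:M^{N+1}\to M^N$ by
\begin{align*}
  \iota(x\otimes y)&=\varphi(x\otimes\xi)\otimes K_\eta y
    &&(x\in V,\ y\in V(\eta)^{\otimes N}\otimes V'),\\
  \pi(x\otimes z\otimes y)&=\xi^*(z)\,K_\eta^{-1}x\otimes y
    &&(x\in V\otimes V(\eta)^{\otimes N},\ z\in V(\eta),\ y\in V').
\end{align*}
These maps have weights $\eta$ and $-\eta$.

\begin{lem}\label{lem:tower}
  We have $\iota E_i=E_i\iota$ and $\pi F_i=F_i\pi$. Moreover, $\pi\iota=D$ on
  $M^0$, and $\pi\iota=\iota\pi$ on $M^N$ for $N\ge1$. Consequently,
  \begin{equation}\label{eq:tower}
    \tr(\iota\pi\mid M^N_{\mu+N\eta})=\tr(D\mid M_\mu)\qquad(N\ge1).
  \end{equation}
\end{lem}

\begin{proof}
  The first two identities follow from the coproduct, the relations $E_i\xi=0$
  and $\xi^*F_i=0$, and
  \[
    K_\eta E_i=v^{(\alpha_i,\eta)}E_iK_\eta,\qquad
    K_\eta^{-1}F_i=v^{(\alpha_i,\eta)}F_iK_\eta^{-1}.
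  \]
  The identity on $M^0$ is the definition of $D$. For $N\ge1$, take $x\in V$,
  $y\in V(\eta)^{\otimes(N-1)}$, $z\in V(\eta)$ and $y'\in V'$. Both composites
  send $x\otimes y\otimes z\otimes y'$ to
  $\xi^*(z)\,\varphi(K_\eta^{-1}x\otimes\xi)\otimes y\otimes K_\eta y'$.
  Finally, the left side of \eqref{eq:tower} equals
  $\tr(\pi\iota\mid M^{N-1}_{\mu+(N-1)\eta})$, so \eqref{eq:tower} follows by
  induction.
\end{proof}

From now on, every gap $o$ also carries a \emph{level} $N(o)\ge0$. The level
drops by one across the positive special letter, rises by one across the
negative special letter, and is otherwise constant. A swap changes only the
level of the middle gap and never lowers it.

Let $m$ be a loop whose special powers are $1$ and whose ordinary powers are
nonnegative. Replace each positive letter $k$ of label $i$ by $E_i^{(a_k(m))}$,
and each negative one by $F_i^{(a_k(m))}$. Replace the positive special letter
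by $\pi$ and the negative one by $\iota$. Going once around the word from a gap
$o$ gives an endomorphism of $M^{N(o)}_{m(o)}$. Its trace does not depend on
$o$, and we denote it by $\tau_\ww[m]$. For all other loops put
$\tau_\ww[m]=0$. The resulting series $\tau_\ww$ has finite support.

\begin{prop}\label{prop:invariance}
  For every swap and every $p\in\Gamma_\ww$, we have
  $\inc_p(\tau_\ww)=\inc_{\rho(p)}(\tau_{\ww'})$.
\end{prop}

\begin{proof}
  Identify the two lattices by $\sigma$. In an inessential swap the two
  operators commute, by Lemma~\ref{lem:tower} or because $E_iF_j=F_jE_i$ for
  $i\neq j$. So neither the series nor the seed changes. In an essential swap,
  adding $\gamma_{kl}$ lowers the powers of $k$ and $l$ by one. Hence
  \eqref{eq:EF} and \eqref{eq:b} give \eqref{eq:mut} for $f=\tau_\ww$ and
  $f'=\tau_{\ww'}$. Now apply Lemmas~\ref{lem:swap} and \ref{lem:mut}.
\end{proof}

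\section{The rotation algorithm}\label{sec:rot}

Let $u$ be as in \eqref{eq:monomial}. After inserting factors with exponent
zero, we may assume that every $E_i$ and $F_i$ occurs. Let $\ww_0$ be the
circular word
\[
  \iota,\ \pi,\ Z_1,\ \dots,\ Z_r,
\]
with level $1$ between $\iota$ and $\pi$ and level $0$ elsewhere. The monomial
determines a loop $m_u$, and
\begin{equation}\label{eq:mu}
  \tau_{\ww_0}[m_u]=\tr(uD\mid M).
\end{equation}

\begin{algo}\label{algo}
  Read $\ww_0$ starting at $\iota$, and use swaps to move all negative letters
  in front of all positive letters. Call the result $\ww_1$. It consists of a
  positive block beginning with $\pi$ and a negative block beginning with
  $\iota$. In such a word, let $o$ be the gap before $\pi$ and $o'$ the gap
  before $\iota$.

  To obtain $\ww_{N+1}$, read $\ww_N$ starting at $o$, and again move all
  negative letters in front of all positive ones, by a fixed sequence of swaps.
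  We call this a \emph{round}. For $p\in\Gamma_{\ww_0}$, let
  $p_N\in\Gamma_{\ww_N}$ be its image under the maps $\rho$.
\end{algo}

In a round, each positive letter is swapped once with each negative letter. The
gap $o$ of $\ww_N$ is untouched and becomes the gap $o'$ of $\ww_{N+1}$. The
words $\ww_N$ with $N\ge1$ differ only in their levels, and $o$ has level $N$ in
$\ww_N$.

For a loop $p$ of $\ww_N$ with special powers $1$, define
\[
  \theta(p)=\sum_{\substack{l\text{ ordinary}\\ \epsilon_l=-1}}a_l(p)\beta_l,
  \qquad
  w_k(p)=\begin{cases}
    (\beta_k,\bar p_k)&\text{if }\epsilon_k=1,\\
    (\beta_k,\bar p_k-p(o'))&\text{if }\epsilon_k=-1.
  \end{cases}
\]
Then $p(o)-p(o')=\eta-\theta(p)$. Since the loop closes up, the positive letters
and the negative letters of a given label have the same total power. We call $p$
\emph{stable} if $\theta(p)=0$ and
\begin{equation}\label{eq:stable}
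  w_k(p)+w_l(p)\ge0
\end{equation}
for all positive $k$ and negative $l$ with the same label in $I$.

Suppose that no power has changed in a round up to the swap of such a pair
$k,l$. The letters between the starting gap and this pair are then the positive
letters preceding $k$ and the negative letters preceding $l$. So the two outer
weights have average $\bar p_k+\bar p_l-p(o')$, and \eqref{eq:b} gives
$b_\gamma=-(w_k(p)+w_l(p))/d_i$. Therefore \emph{a round changes no power if and
only if all the inequalities \eqref{eq:stable} hold}. In that case the round adds
$\eta-\theta(p)$ to the weight of every gap.

\begin{lem}\label{lem:terminate}
  If $\inc_p(\tau_{\ww_0})\ne0$, then $p_N$ is stable for all large $N$.
\end{lem}

\begin{proof}
  By Proposition~\ref{prop:invariance} and Lemma~\ref{lem:theta}, we have
  $p_N\preceq m$ for some $m$ in the support of $\tau_{\ww_N}$. In particular,
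  $p_N$ has special powers $1$. Since $m(o)$ is a weight of $M^N$,
  \eqref{eq:order} shows that
  \[
    p_N(o)-N\eta=p_1(o)-\eta-\sum_{j=2}^N\theta(p_j)
  \]
  lies below a weight of $M$ in the dominance order. Hence the coordinates of
  $\sum_{j=2}^N\theta(p_j)$ in the basis of simple roots are bounded below,
  uniformly in $N$.

  Powers never increase, so the coordinates of $\theta(p_j)$ are weakly
  decreasing integers. By the bound, they are nonnegative. Thus $\theta(p_j)$
  eventually equals a fixed $\theta\in\sum_i\NN\alpha_i$, and from then on no
  power changes. All later loops satisfy \eqref{eq:stable}. Each further round
  adds $(\alpha_i,\eta-\theta)$ to the left side of the inequalities with label
  $i$, and every label occurs. So $\eta-\theta$ is dominant. As $\eta$ is
  minuscule, $\theta=0$.
\end{proof}

\begin{lem}\label{lem:stable}
  If $p\in\Gamma_{\ww_N}$ is stable, then $\inc_p(\tau_{\ww_N})=\tau_{\ww_N}[p]$.
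\end{lem}

\begin{proof}
  Let $m\succeq p$ lie in the support of $\tau_{\ww_N}$. Across a letter $k$, the
  inner product of the weights of $m$ and $p$ changes by
  $\epsilon_k\bigl(a_k(p)(\beta_k,\bar m_k)+a_k(m)(\beta_k,\bar p_k)\bigr)$.
  Summing over each block turns \eqref{eq:form} into
  \[
    \langle m,p\rangle=(m(o'),p(o'))-(m(o),p(o))-\sum_ka_k(m)(\beta_k,\bar p_k).
  \]
  We have $p(o')=p(o)-\eta$ and
  $m(o')=m(o)+\sum_{\epsilon_l=-1}a_l(m)\beta_l$, so the right side equals
  $-(m(o),\eta)-\sum_ka_k(m)w_k(p)$. The special letters come first in their
  blocks. Their values of $w_k(p)$ are therefore $-(\eta,p(o)-\eta/2)$ and
  $-(\eta,\eta/2)$. Hence
  \[
    \langle m,p\rangle=-\bigl(m(o)-p(o),\eta\bigr)
    -\sum_{k\text{ ordinary}}a_k(m)w_k(p).
  \]
  By \eqref{eq:order}, $(m(o)-p(o),\eta)\ge0$. For a fixed label, the powers
  $a_k(m)$ are nonnegative and have the same total $a$ over the positive and over
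  the negative letters. That label contributes at least
  $a(\min_kw_k(p)+\min_lw_l(p))$ to the sum, where $k$ and $l$ run over its
  positive and negative letters. This is nonnegative by \eqref{eq:stable}. Thus
  $\langle m,p\rangle\le0$, and Lemma~\ref{lem:ray} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  \emph{Existence and positivity.}
  Let $e(\mu,N)$ be the loop of $\ww_N$ with special powers $1$, ordinary powers
  $0$, and weight $\mu+N\eta$ at $o$. For this loop, the left side of
  \eqref{eq:stable} is $(\alpha_i,\mu+N\eta)$. So it is stable exactly when
  $\mu+N\eta$ is dominant, and then a round sends it to $e(\mu,N+1)$. This happens
  for large $N$ if and only if $\mu\in P_\eta^+$. The maps $\rho$ are bijections.
  Hence for each $\mu\in P_\eta^+$ there is a unique $p^\mu\in\Gamma_{\ww_0}$ with
  $p^\mu_N=e(\mu,N)$ for all large $N$. The loops $p^\mu$ are distinct and do not
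  depend on the marker. Proposition~\ref{prop:invariance},
  Lemma~\ref{lem:stable} and \eqref{eq:tower} give
  \[
    \inc_{p^\mu}(\tau_{\ww_0})=\tau_{\ww_N}[e(\mu,N)]=\tr(D\mid M_\mu).
  \]

  Conversely, suppose that $\inc_p(\tau_{\ww_0})\ne0$. By
  Lemmas~\ref{lem:terminate} and \ref{lem:stable}, for large $N$ the loop $p_N$ is
  stable and lies in the support of $\tau_{\ww_N}$. Its ordinary powers are then
  nonnegative, and they vanish because $\theta(p_N)=0$. So $p$ is one of the
  $p^\mu$. Lemma~\ref{lem:theta} now gives the finite expansion
  \[
    \tau_{\ww_0}=\sum_{\mu\in P_\eta^+}\tr(D\mid M_\mu)\,\vartheta_{p^\mu}.
  \]
  By \eqref{eq:mu}, identity \eqref{eq:main} holds with
  $c^\eta_\mu(u)=\vartheta_{p^\mu}[m_u]\in\NN[v^{\pm1}]$.

  \emph{Uniqueness.}
  Let $S$ be the finite set of dominant weights lying weakly below a given
  dominant weight. Take $V=\bigoplus_{\lambda\in S}V(\lambda)$ and $V'$ trivial.
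  It suffices to show that the linear map
  \begin{equation}\label{eq:bij}
    \bigoplus_{\lambda\in S}\End_U\bigl(V(\lambda)\otimes V(\eta)\bigr)\ni\varphi
    \longmapsto\bigl(\tr(D\mid V_\mu)\bigr)_{\mu\in WS\cap P_\eta^+}
  \end{equation}
  is bijective.

  If $\varphi$ lies in the kernel, then $\tr(uD\mid V)=0$ for all $u$, by
  \eqref{eq:main}. The monomials span the weight-preserving elements of
  $\bigoplus_\lambda\End V(\lambda)$, so $D=0$. Thus $\pi\varphi$ vanishes on
  $V\otimes\xi$. This subspace generates $V\otimes V(\eta)$ under the $F_i$, so
  $\pi\varphi=0$. Every highest weight vector of $V\otimes V(\eta)$ has a nonzero
  component in $V\otimes\xi$. Hence the image of $\varphi$ contains no highest
  weight vector, and $\varphi=0$.

  Since $\eta$ is minuscule, $V(\lambda)\otimes V(\eta)$ is the multiplicity-free
  sum of the $V(\lambda+\eta')$, over the $\eta'\in W\eta$ that are dominant for
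  the stabilizer $W_\lambda$. Their number is
  $|W_\lambda\backslash W/W_\eta|=|W\lambda\cap P_\eta^+|$. So the source and
  target of \eqref{eq:bij} have the same dimension.
\end{proof}

\begin{remark}\label{rem:sharp}
  Let $\g=\mathfrak{sl}_2$, let $\eta=\alpha$ be the positive root, and let
  $S=\{0,\alpha\}$. The source of \eqref{eq:bij} has dimension $4$ and the target
  has dimension $3$. The injectivity argument used only \eqref{eq:main}. So for
  this nonminuscule weight, some monomial has no expansion of the form
  \eqref{eq:main}, whether positive or not.
\end{remark}

\section{The Hessenberg case}\label{sec:hess}

We begin by reading the $g$-functions off from colorings.

\begin{lem}\label{lem:Y}
  We have $Y_\mm=\sum_{k=1}^nx_1e_{k-1}(x_2,x_3,\dots)\,g_{\mm,n-k}(x;q)$.
\end{lem}

\begin{proof}
  Clearly $Y_{\mm_1+\mm_2}=Y_{\mm_1}X_{\mm_2}$, so by (H1)--(H3) it suffices to
  treat paths. Put $X_{\pp_0}=1$ and $Y_{\pp_0}=0$. By \eqref{eq:AN} and (H4),
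  $\sum_nX_{\pp_n}t^n=R(t)\prod_{c\ge1}(1+x_ct)$. Removing the vertex $1$ gives
  $Y_{\pp_n}=x_1(X_{\pp_{n-1}}-Y_{\pp_{n-1}})$. Hence
  \[
    \sum_nY_{\pp_n}t^n=x_1t\prod_{c\ge2}(1+x_ct)\,R(t),
  \]
  which is the claim by (H4).
\end{proof}

Let $\g=\gl_n$ and $q=v^{-2}$. We use the model of quantum skew Howe duality
\cite{CKM}. The quantum exterior algebra $\Lambda=\bigoplus_a\Lambda^a$ has a
basis of subsets of $[n]$. The operator $E_j$ replaces $j+1$ by $j$, and $F_j$
replaces $j$ by $j+1$, with result zero when this is impossible. Fix $L\ge n$
colors. A basis vector of $\Lambda^{\otimes L}$ places a set $C_j\subseteq[L]$ of
colors on each site $j\in[n]$. Its weight is $(|C_1|,\dots,|C_n|)$, and we put
$x^C=\prod_j\prod_{c\in C_j}x_c$. The coproduct gives two rules.
\begin{enumerate}
\item Let $C_j=\{c\}$ and $|C_{j+1}|=a$. If $c\in C_{j+1}$, then $E_j^{(a)}$ gives
  zero. Otherwise it moves all of $C_{j+1}$ to site $j$, with the factor
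  $v^{|\{c'\in C_{j+1}:\,c'>c\}|}$.
\item If $C_{j+1}=\emptyset$, then $F_j$ is the sum over $c\in C_j$ of the moves of
  $c$ to site $j+1$, with the factors $v^{-|\{c'\in C_j:\,c'>c\}|}$.
\end{enumerate}

Put $\mm(0)=0$ and $u_\mm=u_1u_2\cdots u_{n-1}1_{(1^n)}$. Here $u_j$ first applies
$E_j^{(\mm(j)-j)}$. It then applies $F_{l-1}\cdots F_{j+1}F_j$ for each $l$ with
$\max(j,\mm(j-1))<l\le\mm(j)$, in decreasing order of $l$.

\begin{lem}\label{lem:diag}
  The diagonal entry of $u_\mm$ at the basis vector $C_j=\{\kappa(j)\}$ is
  $v^{\area(\mm)}q^{\inv_\mm(\kappa)}$ if $\kappa$ is proper, and zero otherwise.
\end{lem}

\begin{proof}
  The product $F_{l-1}\cdots F_j$ carries one color from site $j$ through empty
  sites to site $l$, which is not touched again. In a diagonal entry this color
  must be $\kappa(l)$. By descending induction on $j$, the operator
  $E_j^{(\mm(j)-j)}$ therefore merges the colors $\kappa(j+1),\dots,\kappa(\mm(j))$
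  with $\kappa(j)$. By rule (1), the merges are all nonzero exactly when $\kappa$
  is proper. They contribute a factor $v$ for each edge $j<l$ with
  $\kappa(j)<\kappa(l)$.

  When $\kappa(l)$ is sent back to site $l$, the colors left behind are those of
  the neighbors $i<l$ of $l$. By rule (2), we gain a factor $v^{-1}$ for each such
  $i$ with $\kappa(i)>\kappa(l)$. The total is
  $v^{\area(\mm)-2\inv_\mm(\kappa)}$.
\end{proof}

Let $\eta=(1^d,0^{n-d})$ and $\varphi=1$. Split the variables as
$x'=(x_1,\dots,x_s)$ and $x''=(x_{s+1},\dots,x_L)$. Apply Theorem~\ref{thm:main} to
$V=\Lambda^{a_1}\otimes\dots\otimes\Lambda^{a_s}$ and
$V'=\Lambda^{a_{s+1}}\otimes\dots\otimes\Lambda^{a_L}$. Multiplying by $x^a$ and
summing over $a$, we obtain, for every monomial $u$,
\begin{equation}\label{eq:two}
  \sum_C(uD)_{C,C}\,x^C=\sum_{\mu\in P_\eta^+}c^\eta_\mu(u)
  \prod_{j\le d}e_{\mu_j}(v^{-1}x',vx'')\prod_{j>d}e_{\mu_j}(x).
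\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:g}]
  Take $u=u_\mm$ and $d=1$. Subtract \eqref{eq:two} for $s=1$ from \eqref{eq:two}
  for $s=0$, and divide by $v-v^{-1}$. By Lemma~\ref{lem:diag}, the result is
  \[
    v^{\area(\mm)}Y_\mm=\sum_{k=1}^nv^{k-1}x_1e_{k-1}(x_2,\dots,x_L)
    \sum_{\lambda\vdash n-k}c^\eta_{(k,\lambda)}(u_\mm)\,e_\lambda(x).
  \]
  The polynomials
  $x_1e_{k-1}(x_2,\dots,x_L)=\sum_{j=1}^k(-1)^{j-1}x_1^je_{k-j}(x)$, for
  $1\le k\le n\le L$, are linearly independent over the symmetric polynomials.
  Comparing with Lemma~\ref{lem:Y} gives the formula. The remaining assertions
  follow from Theorems~\ref{thm:main} and \ref{thm:HHKKO}.
\end{proof}

\begin{remark}\label{rem:JL}
  For $u=u_\mm$, the left side of \eqref{eq:two} counts proper colorings with an
  extra factor $q$ for each vertex of $[d]$ colored from $x'$, up to a power of
  $v$. After reversing the vertices, this is the marked coloring function of
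  \cite[(3.3)]{JL}. Identity \eqref{eq:two} also applies to monomials such as
  $(F_{i_r}E_{i_r})\cdots(F_{i_1}E_{i_1})1_{(1^n)}$, which represent arbitrary
  products of Kazhdan--Lusztig generators of the Hecke algebra.
\end{remark}

\begin{remark}
  For $\g=\mathfrak{so}_{2n}$ or $\mathfrak{sp}_{2n}$ and $v=1$, replace $\Lambda$
  by the exterior algebra of $\CC^{2n}$. The $\mu$-weight space of
  $\Lambda^{\otimes L}$ then has generating function
  $(x_1\cdots x_L)^n\prod_je_{L+\mu_j}(x_1^{\pm1},\dots,x_L^{\pm1})$. So in these
  types Theorem~\ref{thm:main}, with $\eta=0$, is again an $e$-positivity
  statement, now for the alphabet $x_1^{\pm1},\dots,x_L^{\pm1}$.
\end{remark}

\section{Total positivity}\label{sec:TP}

\begin{proof}[Proof of Corollary~\ref{cor:TP}]
  We work in setting (C). The weights of $V(\eta)$ form one $W$-orbit and have
  multiplicity one. Hence an equivariant map $G\to\End V(\eta)$ is diagonal on
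  $H$, and its entry at $\xi$ is a $W_\eta$-invariant function on $H$. This entry
  determines the map, because the conjugates of $H$ are dense in $G$.

  Since \eqref{eq:bij} is bijective, we can choose $V$ and $\varphi$ with
  $\tr(\varphi_\eta\mid V_\nu)=\delta_{\mu,\nu}$ for all $\nu\in P_\eta^+$. The
  partial trace $\Phi(g)=\tr_V((g\otimes1)\varphi)$ is regular and equivariant, and
  $\xi^*\Phi(g)\xi=\tr(g\varphi_\eta\mid V)$. On $H$ this function is
  $W_\eta$-invariant, so it is the orbit sum of $\mu$. Thus $\Phi=\Phi_\mu$.
  Expanding the exponentials and using \eqref{eq:main}, the coefficient of
  $t_1^{a_1}\cdots t_r^{a_r}h^\nu$ is
  \[
    c^\eta_\mu\bigl(Z_r^{(a_r)}\cdots Z_1^{(a_1)}1_\nu\bigr)\in\NN
  \]
  when the product has total weight zero, and it vanishes otherwise.
\end{proof}

\end{document}
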